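\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Z{{\mathbb Z}}
\newcommand\A{{\mathbb A}}
\newcommand\U{{\mathbb U}}
\newcommand\bP{{\mathbb P}}
\newcommand\M{\mathrm{MP}}
\newcommand\Bif{\mathrm{Bif}}
\newcommand\Qbar{\overline{\Q}}
\newcommand\Cbar{\overline{C}}
\newcommand\Lbar{\overline{L}}
\newcommand\hhat{\hat{h}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{The Dynamical Zilber--Pink Conjecture for quartic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve over $\Qbar$ in the moduli space of degree $d$ polynomials, along which no critical orbit relation holds. The Zilber--Pink principle predicts that only finitely many points of $C$ satisfy two independent critical orbit relations. For $d=3$ this is the Dynamical Andr\'e--Oort Conjecture, and for $d\ge 4$ it is stronger. We prove the prediction for $d=4$. In every degree, we prove it for the points at which at least one critical point is preperiodic, or has small canonical height.
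\end{abstract}

\maketitle

\section{Introduction}

We prove the Zilber--Pink strengthening of the Dynamical Andr\'e--Oort Conjecture for curves over $\Qbar$, in the first moduli space where the two statements differ. A large part of the result holds in all degrees, and in Bogomolov form; see Theorem~\ref{all degrees}.

\begin{theorem}\label{quartic}
An irreducible curve over $\Qbar$ in the moduli space of quartic polynomials contains infinitely many points satisfying two independent critical orbit relations if and only if some critical orbit relation holds identically on it.
\end{theorem}

We first explain the terminology and the context. According to the Zilber--Pink principle, a curve which lies in no proper special subvariety should meet the union of all special subvarieties of codimension two in a finite set. The study of this problem for curves in tori goes back to Bombieri, Masser and Zannier \cite{BMZ}. For curves in $Y(1)^3$, it was solved under an asymmetry condition by Habegger and Pila \cite{HP}, and recently in general by Papas \cite{Papas}. A statement of Andr\'e--Oort type concerns only the special subvarieties of dimension zero.

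Baker and DeMarco \cite{BD} proposed that the special subvarieties of the moduli space $\M_d$ of degree $d$ polynomials are those defined by critical orbit relations. Two points $x,y$ are \emph{related} under a polynomial $g$ if the orbit of $(x,y)$ under $(g,g)$ is not Zariski dense in $\A^2$. This happens when one of them is preperiodic, and when their orbits \emph{collide}, i.e.\ $g^m(x)=g^n(y)$ for some $m,n$. For the remaining possibilities, see Lemma~\ref{relations}. The \emph{rank} of $g$ is the largest number of non-preperiodic, pairwise unrelated critical points. We say that $g$ satisfies \emph{$m$ independent critical orbit relations} if its rank is at most $d-1-m$. A relation holds \emph{on} a curve if it holds at the generic point. The prediction for curves then reads:

\smallskip
\noindent$(\mathrm{ZP}_d)$ \emph{An irreducible curve in $\M_d$ on which no two critical points are related contains only finitely many polynomials of rank at most $d-3$.}
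\smallskip

The polynomials of rank zero are the post-critically finite (PCF) ones. Thus $(\mathrm{ZP}_3)$ is the Dynamical Andr\'e--Oort Conjecture for cubic polynomials, proved by Ghioca and Ye \cite{GY} and by Favre and Gauthier \cite{FG1}. That conjecture was later proved for curves of polynomials \cite{FG3}, for curves of rational maps \cite{JX1}, and finally in all dimensions by Ji and Xie \cite{JX3}. Uniform versions appear in \cite{DMY}. On a curve, all of these results concern parameters at which \emph{two} marked points have small canonical height. The same is true when two orbits are required to collide at a prescribed target, as in \cite{GS}. A relation $g^n(x)=g^n(y)$, on the other hand, only says that two heights are equal.

To state our result in arbitrary degree, let $\M_d^{cm}\simeq\A^{d-1}$ be the space of polynomials
$$f(z)=c_0+d\int_0^z(x-c_1)\cdots(x-c_{d-1})\,dx,\qquad c_1+\dots+c_{d-1}=0,$$
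with marked critical points $c_1,\dots,c_{d-1}$. It is a finite cover of $\M_d$. We write $f_t$ for the polynomial given by a point $t$, and $\hhat_g(x)=\lim d^{-n}h(g^n(x))$ for the canonical height.

\begin{theorem}\label{all degrees}
Let $d\ge4$, let $C\subset\M_d^{cm}$ be any irreducible curve over $\Qbar$, and let $i,j,k\in\{1,\dots,d-1\}$ be distinct. The following are equivalent:
\begin{itemize}
\item[(1)] for infinitely many $t\in C(\Qbar)$, the point $c_i(t)$ is preperiodic and $c_j(t),c_k(t)$ are related under $f_t$;
\item[(2)] two of the points $c_i,c_j,c_k$ are related on $C$;
\item[(3)] there is a non-repeating sequence $t_n\in C(\Qbar)$ such that $c_j(t_n),c_k(t_n)$ are related under $f_{t_n}$ and $\hhat_{f_{t_n}}(c_i(t_n))\to0$.
\end{itemize}
\end{theorem}

\begin{cor}\label{corollary}
Let $d\ge3$ and let $C\subset \M_d^{cm}$ be an irreducible curve over $\Qbar$ on which no two critical points are related. There is $\eps>0$ such that only finitely many polynomials in $C(\Qbar)$ have both rank at most $d-3$ and a critical point of canonical height less than $\eps$.
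\end{cor}

For $d=3$ the corollary is the finiteness theorem for PCF points of \cite{GY,FG1}. The content of Theorem~\ref{all degrees} is that (3) implies (2). Its proof uses the known result for two small heights (Theorem~\ref{two small}). We do not prove all of $(\mathrm{ZP}_d)$ for $d\ge5$: the points at which every critical height is bounded away from zero remain untreated. Our bounds are not effective.

The main difficulty is to show that a parameter at which orbits first collide at time $n$ has degree $\gg d^n$. We obtain roots of unity of large order from non-Archimedean B\"ottcher coordinates, an idea used by Schmidt \cite{Schmidt} for a fixed polynomial. In a family one must first find a place at which this works. For Theorem~\ref{all degrees} we find it by an argument in the spirit of Runge's method. For Theorem~\ref{quartic} we also need a separate analysis at the prime $2$.

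\medskip
\noindent{\bf Outline of the article.} Section~\ref{prelim} collects background. Section~\ref{runge section} shows that the roots of unity attached to a collision are equidistributed as the place varies. Section~\ref{rigid section} proves a singularity statement for bifurcation measures. These are combined in Section~\ref{mixed section} to treat one collision at parameters of small height. Section~\ref{quartic section} treats the collision of all three critical orbits of a quartic, and Section~\ref{final} completes the proofs.

\section{Dynamics of polynomials along a curve}\label{prelim}

In this section we fix notation and recall the results on which we rely.

Let $d\ge3$, and let $C$ be the normalization of a closed irreducible curve in $\M_d^{cm}$ defined over $\Qbar$. Let $\Cbar$ be its smooth completion. The points of $\Cbar\setminus C$ are the \emph{punctures}. A \emph{marked point} is a function $a\in\Qbar[C]$. It is \emph{active} if it is not preperiodic on $C$. We put $a_n=f^n(a)$, a function of degree $O(d^n)$. We fix a number field $K$ over which $C$, its punctures and the marked points under consideration are defined. The group of $N$-th roots of unity is $\U_N$. When $t$ runs through a sequence, the symbols $O$, $o$, $\ll$, $\asymp$ refer to that sequence, and we pass to subsequences freely.

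\subsection{Escape rates and the B\"ottcher coordinate}
The following facts are standard; see \cite[Chapter~2]{FG3}. Let $g\in\M_d^{cm}$ be defined over a complete valued field of characteristic zero. Put $G_g(z)=\lim d^{-n}\log^+|g^n(z)|$ and $\|g\|=\max(1,|c_0|^{1/d},|c_1|,\dots,|c_{d-1}|)$. There is a constant $\kappa\ge1$, depending only on $d$ and on the restriction of the absolute value to $\Q$, such that, with $R=\kappa\|g\|$,
\begin{equation}\label{green}
\bigl|G_g(z)-\log^+|z|\bigr|\le\log R,\qquad \log\|g\|\le\max_{i\ge1}G_g(c_i)+\log \kappa.
\end{equation}
One can take $\kappa=1$ in the non-Archimedean case if the residue characteristic is zero or large.

The B\"ottcher coordinate $\Phi(z)=z+O(1/z)$ satisfies $\Phi\circ g=\Phi^d$, and $\Phi(z)/z$ is a power series over $\Z[1/d!]$ in $c_0/z^d,c_1/z,\dots,c_{d-1}/z$. We may choose $\kappa$ so that the region $|z|>R$ is forward invariant, and so that on this region $\Phi$ converges, is injective, and satisfies $|\Phi(z)-z|\le R$ and $\log|\Phi|=G_g$. For $|x|,|y|>R$ we therefore have
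\begin{equation}\label{ratio}
g^m(x)=g^m(y)\iff \Phi(y)/\Phi(x)\in\U_{d^m}.
\end{equation}

\subsection{Height functions}
For a marked point $a$ and a place $w$, let $G_{a,w}(t)$ be the $w$-adic escape rate of $a(t)$ under $f_t$. A sum over the places $w$ of a number field $L$ always carries the weights $[L_w:\Q_w]/[L:\Q]$. With this convention, for $L$ large enough,
$$\hhat_a(t):=\hhat_{f_t}(a(t))=\sum_wG_{a,w}(t).$$
The part of this sum coming from a set of places is called its \emph{contribution}.

Suppose $a$ is active. By \cite{FG2,FG3}, the functions $G_{a,v}$ define a continuous semipositive adelic metric on the $\Q$-line bundle of a nonzero effective divisor $D_a$ supported at the punctures. The resulting metrized bundle $\Lbar_a$ has height function $\hhat_a$, and $\Lbar_a^2=0$. In particular, for a fixed nonnegative ample height $h$ on $\Cbar$,
\begin{equation}\label{comparable}
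\hhat_a(t)+1\asymp h(t)+1.
\end{equation}
The next theorem is a case of \cite[Theorem~1.4]{JX3}; see also \cite[Theorem~B]{FG3}.

\begin{theorem}\label{two small}
If $a$ and $b$ are unrelated on $C$, then $\liminf(\hhat_a(t)+\hhat_b(t))>0$ along every non-repeating sequence in $C(\Qbar)$.
\end{theorem}

\begin{prop}\label{equi}
Let $a,c$ be active, and let $\hhat_c(t)\to0$ along a non-repeating sequence. For each place $v$ of $K$, the Galois orbits of $t$ equidistribute on the analytic curve $C_v^{an}$ with respect to $\nu_v=dd^cG_{c,v}/\deg D_c$. Moreover,
$$\lim\hhat_a(t)=\sum_v\int G_{a,v}\,d\nu_v.$$
\end{prop}

\begin{proof}
The first assertion is the equidistribution theorem \cite{Yuan}. By the variational principle and the Mahler formula of Chambert-Loir and Thuillier \cite{CT},
$$\lim\hhat_a(t)=\frac{\Lbar_c\cdot\Lbar_a}{\deg D_c}=\frac{h_{\Lbar_c}(D_a)}{\deg D_c}+\sum_v\int G_{a,v}\,d\nu_v.$$
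So it suffices to check, as is done for cubics in \cite{GY}, that every puncture $P$ has height zero. Let $s$ be a uniformizer at $P$. If $P$ has multiplicity $m>0$ in $D_c$, then $G_{c,v}+m\log|s|_v$ tends at $P$ to $d^{-j}\log|\alpha|_v$, where $\alpha$ is the leading coefficient of $f^j(c)$ for a fixed large $j$. The product formula gives height zero. If $m=0$, then each $G_{c,v}$ tends to $0$ at $P$ by the main theorem of \cite{FG2}, because the family degenerates in $\M_d$ at $P$.
\end{proof}

\subsection{Dynamical relations}
For $1\le e<d$ and $\zeta^{(d-1)d!}=1$, consider the series $q_{\zeta,e}=\Phi^{-1}(\zeta\Phi^e)\in\Qbar[C]((1/z))$. Let $\mathcal Q$ be the finite set of those which are polynomials. We have $f\circ q_{\zeta,e}=q_{\zeta^d,e}\circ f$. Hence $\mathcal Q$ is stable under $\zeta\mapsto\zeta^d$. Its elements multiply escape rates by $e$, and applying one of them to a point does not change whether that point is preperiodic, or related to another.

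\begin{lemma}\label{relations}
Let $t\in C(\C)$ lie outside a certain finite subset of $C(\Qbar)$. Let $Z\subset\A^2$ be an irreducible curve, preperiodic under $(f_t,f_t)$, and neither horizontal nor vertical. Up to exchanging $x$ and $y$, an equation $f_t^m(q_t(x))=f_t^n(y)$ with $q\in\mathcal Q$ holds on $Z$. Any two related, non-preperiodic points also satisfy such an equation.
\end{lemma}

\begin{proof}
Discard the parameters for which $f_t$ is conjugate to a power map or, up to sign, a Chebyshev polynomial. By \cite[Theorem~6.24]{MS}, some forward image of $Z$ is the graph of a polynomial $q$ commuting with an iterate of $f_t$. Its leading coefficient $\zeta$ is then a root of unity of order prime to $d$.

By \cite{Beardon,SS}, the symmetries of the Julia set form a group $\Sigma$ of at most $d$ rotations about $0$. Moreover, there is a polynomial $p$ such that the polynomials leaving this set totally invariant are the $\sigma\circ p^r$ with $\sigma\in\Sigma$ and $r\ge0$, and $p\circ\sigma=\sigma^{\deg p}\circ p$. It follows that $q=q_0\circ f_t^m$ with $e=\deg q_0<d$, and that $f_t\circ q\in\Sigma\circ q\circ f_t$. Thus $\zeta^{d-1}\in\Sigma$, and $q_0$ is the specialization of $q_{\zeta,e}$.

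A series outside $\mathcal Q$ specializes to a polynomial for only finitely many $t$, which we discard. Since $\zeta$ is periodic under $\zeta\mapsto\zeta^d$, we have $q_{\zeta,e}\circ f^m=f^m\circ q'$ for some $q'\in\mathcal Q$. For the last assertion, take for $Z$ a one-dimensional component of the orbit closure of the pair.
\end{proof}

\subsection{Bifurcation}
Fix an Archimedean place, and drop it from the notation. The bifurcation measure of $a$ is $\mu_a=dd^cG_a$, where $dd^c\log|z|=\delta_0$. It has no atoms. Its support $\Bif_a$ is the boundary of $\{G_a=0\}$, and is the set where $(a_n)$ fails to be normal.

\begin{lemma}\label{bif}
Let $c$ be an active critical point.
\begin{itemize}
\item[(i)] Every open set meeting $\Bif_c$ contains parameters at which $c$ is periodic, with arbitrarily large period.
\item[(ii)] No nonempty open subset of $\Bif_c$ lies in a real analytic curve.
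\item[(iii)] There are a disc $V\subset C(\C)$ with $\mu_c(V)>0$ and a repelling periodic point $z(t)$, holomorphic on $V$, whose multiplier is never real, and which does not lie identically in a critical orbit.
\end{itemize}
\end{lemma}

\begin{proof}
Montel's theorem, applied with two holomorphic iterated preimages of $c$, gives periodic parameters near every point of the perfect set $\Bif_c$. Each period occurs only finitely often, which proves (i).

If (ii) fails, some disc meeting $\Bif_c$ is cut by a smooth arc into two halves disjoint from $\Bif_c$. Near a parameter of period $p$, the point $c$ is attracted to a cycle of exact period $p$. By normality, $f^{n+p}(c)-f^n(c)\to0$ throughout one of the halves. So each half accounts for at most one period, contrary to (i).

For (iii), fix $t_1\in\Bif_c$ and a large period $p$ as in (i). All roots of the $p$-th dynatomic polynomial of $f_{t_1}$ are repelling of exact period $p$, and no cycle of period $p$ is postcritical on $C$. The product of the multipliers of these roots is a regular function on $C$. It is nonzero at $t_1$ and vanishes somewhere. Hence one of the multipliers is nonconstant near $t_1$, and by (ii) it is non-real at some nearby point of $\Bif_c$.
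\end{proof}

\section{Equidistribution of B\"ottcher ratios}\label{runge section}

In this section we attach roots of unity to a collision, and determine how they are distributed among the places.

Let $a^{(1)},\dots,a^{(r)}$ be active marked points, and suppose that $a^{(1)}_n(t)=\dots=a^{(r)}_n(t)$. Then the $a^{(i)}(t)$ have a common escape rate $G_w(t)$ at each place $w$, and a common height $\hhat(t)$. Fix $k\le n$, put $x_i=a^{(i)}_{n-k}(t)$, and work over a number field containing $K(t)$ and $\U_{d^k}$. If all the $x_i$ lie in the region $|z|_w>R_w$ of \eqref{ratio}, we give $w$ the \emph{label}
$$\beta_w=\bigl(\Phi(x_i)/\Phi(x_1)\bigr)_{2\le i\le r}\in\U_{d^k}^{r-1}.$$

\begin{theorem}\label{runge}
For each $B\ge1$ there is $k_0$ with the following property. Let $t$ run through a non-repeating sequence, with $n=n(t)\to\infty$, such that the points $a^{(i)}_n(t)$ coincide, the points $a^{(i)}_{n-B}(t)$ are pairwise distinct, and $\hhat(t)\gg1$. Fix $k\ge k_0$. After passing to a subsequence, there is a nonempty union $E\subset\U_{d^k}^{r-1}$ of cosets of $\U_{d^{k-k_0}}^{r-1}$ such that
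$$\sum_{w:\ \beta_w=\beta}G_w(t)=\Bigl(\frac1{|E|}+o(1)\Bigr)\hhat(t)\qquad\text{for every }\beta\in E.$$
\end{theorem}

We use a theorem of Zieve and M\"uller \cite[Theorem~1.4]{ZM}. If $g\in\C[z]$ is not conjugate to a power map or, up to sign, a Chebyshev polynomial, and $g^k=p\circ q$, then $p=g^i\circ\hat p$ and $q=\hat q\circ g^{i'}$, with $k-i-i'$ bounded in terms of $\deg g$.

\begin{lemma}\label{saturated}
Let $g\in\C[z]$ have a non-preperiodic critical point $c$, and let $B\ge1$. There is $k_0\ge B$ such that the following holds for $k\ge k_0$. Let $X$ be an irreducible component of $\{g^k(x_1)=\dots=g^k(x_r)\}$ on which the functions $g^{k-B}(x_i)$ are pairwise distinct. Then $X$ is a union of fibres of $(g^{k-k_0},\dots,g^{k-k_0})$.
\end{lemma}

\begin{proof}
Each critical orbit that meets the orbit of $c$ does so within a bounded time. We can thus fix $j>B$ such that $y=g^j(c)$ is not a critical value of $g^B$, and such that, for all $k$, each critical point $x$ of $g^k$ above $y$ satisfies $g^{k-B}(x)=g^{j-B}(c)$.

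Partition a general fibre of $g^k$ into \emph{blocks}, the fibres of $g^{k-B}$. The local monodromy $\sigma$ around $y$ is supported in a single block, and so is each of its conjugates. Let $H$ be the normal closure of $\sigma$ in the monodromy group. By L\"uroth's theorem, the $H$-orbits are the fibres of a polynomial $q$ with $g^k=p\circ q$. Since $\sigma\in H$, the point $y$ is not a critical value of $p$. Hence $p$ is not of the form $g^j\circ\hat p$. The theorem just quoted gives $q=\hat q\circ g^{k-k_0}$, with $k_0$ independent of $k$.

Let $(x_1,\dots,x_r)$ be a general point of $X$, and let $g^{k-k_0}(x_i')=g^{k-k_0}(x_i)$. Some product of conjugates of $\sigma$ sends $x_i$ to $x_i'$. Delete the factors supported outside the block of $x_i$. The remaining product still sends $x_i$ to $x_i'$, and it fixes the other coordinates, as these lie in other blocks. So replacing $x_i$ by $x_i'$ gives another point of $X$.
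\end{proof}

\begin{proof}[Proof of Theorem~\ref{runge}]
By \eqref{green}, some critical point escapes over the Laurent series field of a puncture. So Lemma~\ref{saturated} applies to the generic polynomial $f$. The closure in $\bP^r$ of $\{f^k(x_1)=\dots=f^k(x_r)\}$ meets the hyperplane at infinity transversally, at the points $[0:1:\beta]$ with $\beta\in\U_{d^k}^{r-1}$. The branch at such a point is $\Phi(x_i)=\beta_i\Phi(x_1)$. In particular, all geometric components are defined over $\Qbar(C)$. We may assume that $x=(x_1,\dots,x_r)$ lies on the specialization of a fixed component $X$. Let $E$ be its set of points at infinity. By Lemma~\ref{saturated}, it is a union of cosets as required.

Fix $\beta\in E$ and put $\pi(x)=(x_i-\beta_ix_1)_{i\ge2}$. We claim that
\begin{equation}\label{local}
\log^+\|x\|_w-\log^+\|\pi(x)\|_w=d^{n-k}G_w(t)\,\mathbf 1_{\beta_w=\beta}+O(e_w).
\end{equation}
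Here $e_w=\log R_w+1$ if $w$ is Archimedean or divides $d$, and $e_w=\log R_w$ otherwise; the implied constant may depend on $k$. Indeed, $\log^+|x_i|_w=d^{n-k}G_w(t)+O(e_w)$ for all $i$. If $w$ has no label, all terms in \eqref{local} are therefore $O(e_w)$. If it has one, then $x_i-\beta_ix_1$ differs from $(\beta_{w,i}-\beta_i)\Phi(x_1)$ by a sum of two terms of size at most $R_w$, and \eqref{local} follows.

By \eqref{comparable}, $\sum_we_w\ll h(t)+1\ll\hhat(t)$. So $h(x)\sim d^{n-k}\hhat(t)$, and it remains to show that
\begin{equation}\label{quasi}
h(\pi(x))=\bigl(1-1/|E|+o(1)\bigr)h(x).
\end{equation}
On the smooth projective model of $X$, the pullbacks $M$ and $M'$ of $\mathcal O(1)$ by $[1:x]$ and $[1:\pi(x)]$ have degrees $|E|$ and $|E|-1$. For every $m\ge1$, both classes $M\pm m(|E|M'-(|E|-1)M)$ have positive degree. So they have multiples which are globally generated over a dense open subset of $C$, and there their heights are bounded below by $-O_m(h(t)+1)$. Thus
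$$\bigl||E|\,h(\pi(x))-(|E|-1)h(x)\bigr|\le h(x)/m+O_m(h(t)+1)$$
for all but finitely many $t$. Since $h(t)+1=o(h(x))$ and $m$ is arbitrary, this gives \eqref{quasi}.
\end{proof}

\section{Singularity of bifurcation measures}\label{rigid section}

In this section we work at an Archimedean place. Let $c$ be an active critical point, and let $V$ and $z(t)$ be as in Lemma~\ref{bif}. Write $p$ for the period of $z(t)$ and $\rho(t)$ for its multiplier.

\begin{theorem}\label{singular}
If $a$ is unrelated to $c$ on $C$ and $G_a=0$ on $\Bif_c$, then $\mu_a$ and $\mu_c$ are mutually singular on $V$.
\end{theorem}

As in \cite{JX1}, we rescale at a typical parameter and apply the following case of \cite[Theorem~1.7]{JX2}. Let $g$ be a non-PCF polynomial with equilibrium measure $\mu_g$. Let $\sigma$ be univalent on a disc meeting the Julia set, with $\sigma^*\mu_g=\theta\mu_g$ for some $\theta>0$. Then the graph of $\sigma$ lies in an irreducible algebraic curve which is preperiodic under some $(g^i,g^j)$. Comparing degrees shows that $i=j$. The last step of our proof adapts the translation argument of Levin \cite{Levin}; see also \cite{JX2}.

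\begin{proof}
Suppose the measures are not mutually singular. By differentiation of measures, we can choose $t_0\in V\cap\Bif_c$ outside $C(\Qbar)$, and $\theta>0$, such that the discs $D_r$ about $t_0$ satisfy
$$|\mu_a-\theta\mu_c|(D_r)=o(\mu_c(D_r)),\qquad\mu_c(D_r)\gg r^2\qquad(r\to0).$$
Put $g=f_{t_0}$. It is not PCF, and $z(t_0)$ is not postcritical.

\smallskip
\emph{Step 1: rescaling at $t_0$.} Since $G_c(t_0)=0$, the mean of $G_c$ on $\partial D_r$ is $T(r)=\int_0^r\mu_c(D_s)\,ds/s$. Likewise the mean of $G_a$ is $(\theta+o(1))T(r)$. As $T(r)\gg r^2$, there are $r_k\to0$ with $T(4r_k)\le64\,T(r_k)$. Choose $N_k$ with $1\le d^{N_k}T(r_k)<d$, and put
$$x_k(s)=f^{N_k}(c)(t_0+r_ks),\qquad y_k(s)=f^{N_k}(a)(t_0+r_ks).$$
The functions $d^{N_k}G_c$ and $d^{N_k}G_a$ are nonnegative and subharmonic, with bounded means on $\partial D_{4r_k}$. So they are uniformly bounded on $D_{2r_k}$, and $d^{N_k}\mu_c(D_{2r_k})$ is bounded too. By \eqref{green}, we may assume that $x_k\to x$ and $y_k\to y$ on $|s|<2$. Then
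$$dd^c(G_g\circ y)=\theta\,dd^c(G_g\circ x).$$
This measure is nonzero, since $G_g\circ x$ vanishes at $0$ and has mean at least $1$ on $|s|=1$. Hence $x$ and $y$ are nonconstant, and the quoted theorem applies to a local branch of $y\circ x^{-1}$.

By Lemma~\ref{relations}, we can compose $x_k$ and $y_k$ with fixed families of the form $f^m\circ q$, $q\in\mathcal Q$, so as to arrange that $x=y$. The iterated preimages of $z(t_0)$ are unramified and dense in the Julia set. After composing with a further iterate of $f$, we may therefore assume that $x(s_0)=z(t_0)$ and $x'(s_0)\ne0$ for some $s_0$. The escape rates of $x_k$ and $y_k$ are still positive multiples of $G_c$ and $G_a$.

\smallskip
\emph{Step 2: rescaling at nearby preperiodic parameters.} Let $\phi_t$ be the entire function with $\phi_t(0)=z(t)$, $\phi_t'(0)=1$ and $f_t^p(\phi_t(\xi))=\phi_t(\rho(t)\xi)$. It depends holomorphically on $t$. For $s$ near $s_0$ and $t=t_0+r_ks$, write $x_k(s)=\phi_t(X_k(s))$ and $y_k(s)=\phi_t(Y_k(s))$. Here $X_k$ and $Y_k$ have a common limit $X$, with $X(s_0)=0$ and $X'(s_0)\ne0$.

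Let $s_k\to s_0$ be a zero of $X_k$, and put $\tau_k=t_0+r_ks_k$. The point $c(\tau_k)$ is preperiodic, so $\tau_k$ is algebraic. Since $\tau_k\to t_0$, we may assume that the $\tau_k$ are distinct. By Theorem~\ref{two small}, $a(\tau_k)$ is not preperiodic for large $k$. Thus $\omega_k=Y_k(s_k)$ is nonzero and tends to $0$. Choose $l_k\to\infty$ such that, along a subsequence, $\rho(\tau_k)^{l_k}\omega_k\to\omega\ne0$. Substitute $s=s_k+\xi/(X'(s_0)\rho(\tau_k)^{l_k})$. Then $(\rho(t)/\rho(\tau_k))^{l_k}\to1$, and so
$$\rho(t)^{l_k}X_k(s)\to\xi,\qquad\rho(t)^{l_k}Y_k(s)\to\xi+\omega,$$
locally uniformly in $\xi\in\C$. Put $u=G_g\circ\phi_{t_0}$. In the coordinate $\xi$, positive multiples of $G_c$ converge to $u(\xi)$, and positive multiples of $G_a$ converge to $u(\xi+\omega)$.

Let $J$ be the support of $dd^cu$, which is the boundary of $\{u>0\}$. Each point of $J$ is a limit of rescaled points of $\Bif_c$, where $G_a$ vanishes. Hence $u=0$ on $J+\omega$.

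\smallskip
\emph{Step 3: translations.} Put $\rho=\rho(t_0)$. Since $u(\rho\xi)=d^pu(\xi)$, the function $u$ vanishes on $J+\rho^{-l}\omega$ for every $l$. Let $\Omega$ be a component of $\{u>0\}$. The connected set $\Omega-\rho^{-l}\omega$ avoids $J$, and it meets $\Omega$ for $l\ge l_0$. So it lies in $\Omega$ for $l\ge l_0$.

Consider the additive semigroup generated by the $\rho^{-l}\omega$ with $l\ge l_0$. These vectors tend to $0$ and their directions are recurrent, so its closure contains the ray through each of them. As $\rho$ is not real, these rays lie in no half-plane, and the semigroup is dense in $\C$. Therefore $\Omega=\C$, which contradicts $u(0)=0$.
\end{proof}

\section{Collisions at parameters of small height}\label{mixed section}

In this section we prove the essential case of Theorem~\ref{all degrees}.

\begin{theorem}\label{mixed}
Let $c$ be a critical point and let $a,b$ be marked points, the three being pairwise unrelated on $C$. There is no non-repeating sequence $t\in C(\Qbar)$ such that $\hhat_c(t)\to0$ and $a_n(t)=b_n(t)$ for some $n=n(t)$.
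\end{theorem}

Suppose there is such a sequence, and take $n$ minimal. Then $n\to\infty$, because no function $a_m-b_m$ vanishes identically. By Proposition~\ref{equi} and Theorem~\ref{two small}, $\hhat_a(t)$ tends to a limit $\eta>0$. We may assume that $a(t)$ is never preperiodic and that $f_t$ is never conjugate to $z^d$.

\begin{lemma}\label{arch}
At each Archimedean place, $G_a=G_b=0$ on $\Bif_c$.
\end{lemma}

\begin{proof}
The conjugates of the points $t$ accumulate at every point of $\Bif_c$, so $G_a=G_b$ there. Suppose the common value is positive at some point of $\Bif_c$. For large $j$, the function $u=\Phi(b_j)/\Phi(a_j)$ is holomorphic near this point. By \eqref{ratio}, its values at conjugates of $t$ lie in $\U_{d^n}$. It is nonconstant, since otherwise $a_m=b_m$ on $C$ for some $m$. So $\Bif_c$ lies locally in the curve $|u|=1$, contrary to Lemma~\ref{bif}(ii).
\end{proof}

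\begin{lemma}\label{galois}
Along a subsequence, $[K(t):K]\gg d^n$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{runge} to $a,b$, with $B=1$ and $k=k_0+1$. The set $E$ contains a coset of $\U_d$, hence an element $\beta$ whose order is divisible by every prime factor of $d$. The places with label $\beta$ contribute $\eta/|E|+o(1)$ to $\hhat_a(t)$.

By Lemma~\ref{arch}, the Archimedean integrals in Proposition~\ref{equi} vanish. So there are a finite set $S$ of non-Archimedean places, and continuous functions $0\le\chi_v\le G_{a,v}$ with compact support in $\{G_{a,v}>0\}\subset C_v^{an}$, such that
$$\sum_{v\in S}\int\chi_v\,d\nu_v>(1-1/|E|)\eta.$$
By equidistribution, for every sufficiently late $t$ there is a place $w$ above some $v\in S$ which has label $\beta$, and at which $t$ lies in the support of $\chi_v$.

On these supports $\|f\|$ is bounded and $G_{a,v}$ is bounded away from zero. By \eqref{green}, there is a fixed $j$ such that $u=\Phi(b_j(t))/\Phi(a_j(t))$ is defined at $w$. It belongs to the completion of $K(t)$, and $u^{d^{n-k-j}}=\beta$. So $u$ is a root of unity of order divisible by $d^{n-k-j}$. For each prime $\ell$, the $\ell$-adic cyclotomic character of $K_v$ has open image, so $[K_v(\U_{\ell^m}):K_v]$ is divisible by $\ell^{m-O(1)}$. Applying this to each $\ell\mid d$ gives $[K(t):K]\ge[K_v(u):K_v]\gg d^n$.
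\end{proof}

\begin{proof}[Proof of Theorem~\ref{mixed}]
Fix an Archimedean place, and a disc $V$ as in Theorem~\ref{singular}, with coordinate $s$. Let $\tau\in V$ be a conjugate of one member of the sequence. The orbit of $a(\tau)$ is infinite, so it eventually avoids the critical points, and it eventually agrees with the orbit of $b(\tau)$. For large $m$ we thus have
$$a_m-b_m=\lambda_m(s-\tau)^e+\cdots,\qquad \lambda_{m+1}=f_\tau'(a_m(\tau))\,\lambda_m\ne0,$$
with $e$ independent of $m$. By a theorem of Silverman \cite[Theorem~E]{Silverman}, $\log^+|g^m(x)-\gamma|^{-1}=o(d^m)$ whenever $g,x,\gamma$ are defined over $\Qbar$, $x$ is not preperiodic, and $\gamma$ has infinite backward orbit. Taking for $\gamma$ the critical points of $f_\tau$, we get $\log|\lambda_m|\ge-o(d^m)$.

Locally uniformly, $\log|a_n-b_n|\le d^n(G_a+G_b)+O(1)$. All conjugates $t'$ of $t$ are zeros of $a_n-b_n$. So Jensen's formula on a disc $D(\tau,r)\Subset V$ gives
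$$\sum_{t'\in D(\tau,r)}\log\frac r{|t'-\tau|}\le \frac{d^n}{2\pi}\int_0^{2\pi}(G_a+G_b)(\tau+re^{i\vartheta})\,d\vartheta+o(d^n).$$
Divide by $[K(t):K]$, and use Lemma~\ref{galois} and equidistribution. We obtain
$$\eps\int_V\log^+\frac r{|s-\tau|}\,d\mu_c(s)\le\frac1{2\pi}\int_0^{2\pi}(G_a+G_b)(\tau+re^{i\vartheta})\,d\vartheta,$$
with $\eps>0$ independent of $\tau$ and $r$. The points $\tau$ accumulate at each $x\in V\cap\Bif_c$, so by Fatou's lemma the inequality also holds with $x$ in place of $\tau$. As $G_a(x)=G_b(x)=0$, it then reads
$$\eps\int_0^r\mu_c(D(x,y))\frac{dy}y\le\int_0^r(\mu_a+\mu_b)(D(x,y))\frac{dy}y.$$
By Lemma~\ref{arch} and Theorem~\ref{singular}, however, $(\mu_a+\mu_b)(D(x,y))=o(\mu_c(D(x,y)))$ as $y\to0$, for $\mu_c$-almost every $x\in V$. This is a contradiction.
\end{proof}

\section{Collisions of three critical orbits}\label{quartic section}

In this section $d=4$, and $c_1,c_2,c_3$ are pairwise unrelated on $C$. Fix integers $k_i\ge1$ and put $a^{(i)}=f^{k_i}(c_i)$.

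\begin{theorem}\label{triple}
Only finitely many $t\in C(\Qbar)$ satisfy $a^{(1)}_n(t)=a^{(2)}_n(t)=a^{(3)}_n(t)$ for some $n$.
\end{theorem}

Suppose $t$ runs through a non-repeating sequence of such points. Take $n$ minimal, and put $D=[K(t):K]$. The time at which any two of the three orbits first agree tends to infinity. By Theorem~\ref{two small}, we may assume that the common height satisfies $\hhat(t)\gg1$. In particular, no critical point of $f_t$ is preperiodic.

\subsection{A lower bound for the degree}

\begin{prop}\label{two-adic}
We have $D\gg4^n$.
\end{prop}

\begin{proof}
Assume that $D=o(4^n)$. Embed $\Qbar$ in $\C_2$, and write $f=f_t$ and $x^{(i)}_j=a^{(i)}_j(t)$. We have $f(z)=z^4+2e_2z^2-4e_3z+c_0$, where $e_2,e_3$ are elementary symmetric functions of $c_1,c_2,c_3$. Hence, if $x,y,c_1,c_2,c_3$ have absolute value at most $r$,
\begin{gather}
|f(x)-f(y)-(x-y)^4|\le|2|\,|x-y|\,r^3,\label{frob}\\
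|f'(x)|\le|x-y|\,r^2\quad\text{if $f(x)=f(y)$ and $x\ne y$.}\label{near}
\end{gather}

\emph{Step 1: a critical point is nearly periodic.} Suppose first that $R=\|f\|>1$. Then $|f(c_i)-c_i^4-c_0|<R^4$. If all $|f(c_i)|$ were less than $R^4$, we would get $|c_i-c_j|<R$. This gives $|c_i|<R$, because $c_1+c_2+c_3=0$, and then $|c_0|<R^4$, which is absurd. So some $|f(c_i)|$ equals $R^4$. Since the $x_j^{(i)}$ have the same escape rate, they have a common absolute value $r_j>R$, with $r_{j+1}=r_j^4$. If instead $\|f\|=1$, put $r_j=1$.

Let $\delta_j=\max_{i,i'}|x_j^{(i)}-x_j^{(i')}|/r_j\le1$. By \eqref{frob}, $\delta_j=1$ implies $\delta_{j+1}=1$. So $\delta_0<1$, and therefore $\delta_0\le|2|^{1/[K(t):\Q]}$. Also $\delta_{j+1}\le\max(\delta_j^4,|2|\delta_j)$. Since $D=o(4^n)$, it follows that $\delta_{n-1}\to0$. By \eqref{near}, $|f'(x_{n-1}^{(i)})|/r_{n-1}^3\to0$. This quotient equals $|4|$ when $\|f\|>1$. Hence $\|f\|=1$ and, after renumbering, $x^{(3)}_{n-1}-c_3\to0$.

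On the closed unit disc, $f$ preserves distances equal to $1$ and decreases smaller ones. It contracts distances below $|2|$ by a factor $|2|$ or better. The contraction principle gives a periodic point $z_0$ with $z_0-c_3\to0$. Let $\ell$ be its period, and put $z_j=f^j(z_0)$. Distinct points of the cycle are at distance $1$, and $|x_j^{(i)}-z_{j+k_3}|<1$. Put
$$\eta=2(z_0-c_3)\ne0,\qquad F(w)=f^\ell(z_0+w)-z_0,\qquad\lambda=F'(0)\ne0.$$
For an integer $j_0\ge0$ with $\ell\mid j_0+k_3$, to be chosen below, let $A_m,B_m,\Gamma_m$ be the numbers $x^{(i)}_{j_0+m\ell}-z_0$ for $i=1,2,3$. These are three orbits of $F$ which eventually agree.

\smallskip
\emph{Step 2: the return map.} In each of the two cases below we will check that
\begin{equation}\label{star}
\text{the distance from the cycle to $\{c_1,c_2\}$ is $\gg1$.}
\end{equation}
Assume this for now. Then $|f''(c_3)|\asymp1$. For $0<j<\ell$ we have $|f'(z_j)|\asymp1$, and $|f'(z_j)|=|4|$ with at most two exceptions. For these $j$, and for $x,y$ within a small distance $r$ of $z_j$,
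\begin{equation}\label{linear}
f(x)-f(y)=f'(z_j)(x-y)(1+O(r)).
\end{equation}
Such errors do not accumulate under composition, by the ultrametric inequality. Expanding $f$ at $c_3$, we find that when $r=\max(|w|,|w'|,|\eta|)$ is small,
\begin{equation}\label{return}
F(w)-F(w')=\Delta\,(w-w')\bigl(w+w'+\eta+O(r^2)\bigr),
\end{equation}
where $\Delta=\frac12f''(c_3)\prod_{0<j<\ell}f'(z_j)$. Note that $|\Delta|\le1$, $|\Delta|\asymp|4|^\ell$ and $|\lambda|=|\Delta\eta|$. Since $\Gamma_0$ is a forward image of $-\eta/2$, we get $\Gamma_m=O(\eta^2)$ and $|\Gamma_m|\le|\lambda|^m$.

Suppose that $A_0,B_0$ are small and differ from $\Gamma_0$. Let $p$ and $q$ be the last indices with $A_p\ne\Gamma_p$ and $B_q\ne\Gamma_q$. By \eqref{return},
\begin{equation}\label{last}
A_p=-\eta(1+o(1)),\qquad B_q=-\eta(1+o(1)).
\end{equation}
For $m<p$ we have $|\eta|\le|A_{m+1}|\le\max(|A_m|,|\eta|)^2$, and hence
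\begin{equation}\label{square}
|\eta|\le|A_m|^2,\qquad A_{m+1}=\Delta A_m^2(1+O(A_m)).
\end{equation}
The same holds for $B_m$ when $m<q$. Consequently
\begin{equation}\label{sizes}
|\Delta A_0|^{2^p}=|\Delta\eta|=|\Delta B_0|^{2^q}.
\end{equation}

\emph{Step 3: the case of constant $\ell$.} The points $t$ are bounded, and the nonzero function $f^\ell(c_3)-c_3$ tends to $0$ along them. So we may assume that $t\to t^*\in C(\C_2)$. Let $s$ be a local coordinate at $t^*$. By the implicit function theorem, $z_0$ is analytic in $s$. So are $\lambda$, $\Delta$ and, for fixed $j_0$ and $m$, the quantities $A_m,B_m,\Gamma_m$. We have $|\lambda|\asymp|s|^e$ with $e\ge1$, and $\Gamma_0$ vanishes at $t^*$.

As $F$ has integral coefficients, $|F(w)|\le|w|\max(|\lambda|,|w|)$, and $F$ is injective on the invariant disc $|w|<|\lambda|$. If some $A_m$ vanished at $t^*$, then the orbits of $A_0$ and $\Gamma_0$ would enter this disc in bounded time. They would then agree in bounded time, which is not the case. So no $A_m$, and likewise no $B_m$, vanishes at $t^*$. In particular $c_1,c_2$ are not on the cycle at $t^*$, and \eqref{star} holds.

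Fix $j_0$ so large that Step~2 applies. The numbers $|A_0|,|B_0|,|\Delta|$ are eventually constant. By \eqref{sizes}, $p\to\infty$ and $q-p$ is constant, say $q\ge p$. Put $B_m'=B_{m+q-p}$ and $\rho_m=A_m/B_m'$. By \eqref{last} and \eqref{square}, $\rho_p\to1$ and $\rho_{m+1}=\rho_m^2(1+O(A_m))$ for $m<p$. The residue characteristic is $2$, so $|\rho_0-1|<1$, and this persists at $t^*$. Thus there is a fixed $m_0$ with $|\rho_m-1|<|2|$ for $m_0\le m\le p$. If $m_0$ is large, \eqref{return} gives $|\rho_{m+1}-1|=|2|\,|\rho_m-1|$ for $m_0\le m<p$. The function $A_{m_0}-B_{m_0}'$ is nonzero on $C$, because $c_1,c_2$ are unrelated. Hence, for a fixed $e'$,
$$|\rho_p-1|\gg|2|^p|s|^{e'}.$$
On the other hand, \eqref{return} and \eqref{last} give
$$|\lambda\eta|\,|\rho_p-1|=|A_{p+1}-B_{p+1}'|=|\Gamma_{p+1}-\Gamma_{q+1}|\le|\lambda|^{p+1}.$$
Since $|\eta|\asymp|\lambda|\asymp|s|^e\to0$ and $p\to\infty$, these bounds are incompatible.

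\smallskip
\emph{Step 4: the case $\ell\to\infty$.} The residue class of $c_3$ has exact period $\ell$. We may therefore assume that the points $t$ have distinct images in the canonical reduction of the affinoid $\{\|f\|=1\}$ in $C$. We may also assume that these images all lie on one irreducible component and on no other. Let $|\cdot|_*$ be the Gauss norm of that component. For each $\psi\in\C_2[C]$, the maximum principle gives
\begin{equation}\label{max}
|\psi(t)|\le|\psi|_*\quad\text{for every $t$ in the sequence,}
\end{equation}
and equality holds for all but finitely many $t$.

Put $\alpha_j=a_j^{(1)}-a_j^{(3)}$ and $\alpha'_j=a_j^{(2)}-a_j^{(3)}$. For fixed $j$, the absolute values of $\alpha_j$, $\alpha_j'$ and $\alpha_j-\alpha_j'$ at $t$ are eventually positive constants less than $1$. By \eqref{frob}, these constants tend to $0$ as $j\to\infty$. If $|z_j-c_1|<1$, then $z_{j+k_1}=z_{k_3}$, and so $|\alpha_0(t)|\le\max(|z_j-c_1|,|z_0-c_3|)$. The same argument applies to $c_2$. This proves \eqref{star}.

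Fix a large $j_1$, and take $j_0=\ell-k_3$. Put $\rho=\alpha_{j_0}(t)/\alpha'_{j_0}(t)$. By \eqref{linear}, uniformly for $j_1\le j\le j_0$,
\begin{equation}\label{distortion}
\begin{gathered}
|\alpha_j(t)|\asymp|\alpha'_j(t)|\asymp|4|^j,\qquad |x_j^{(3)}-z_{j+k_3}|=o(|4|^j),\\
\alpha_j(t)/\alpha_j'(t)=\rho+O(|4|^j).
\end{gathered}
\end{equation}
Moreover $|\rho-1|=|\alpha_{j_1}-\alpha'_{j_1}|_*/|\alpha'_{j_1}|_*$ is a positive constant. Thus $|A_0|\asymp|B_0|\asymp|\Delta|\to0$ and $A_0/B_0=\rho+o(1)$.

Now \eqref{sizes} forces $p=q$. So $A_{p+1}=B_{p+1}$, and then $A_p=B_p$ by \eqref{return} and \eqref{last}. As $A_0\ne B_0$, there is $m<p$ with $A_m\ne B_m$ and $A_{m+1}=B_{m+1}$. In particular $p\ge1$. By \eqref{return} and \eqref{square}, $A_m/B_m\to-1$, and hence $\rho^{2^m}\to-1$. The constant $|\rho-1|$ is therefore less than $1$. So $m$ is bounded, since otherwise $\rho^{2^m}$ would tend to $1$ along a subsequence. We may thus assume that $\rho$ tends to a root of unity $\zeta\ne1$.

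Passing to the limit in \eqref{distortion} for each fixed $j\ge j_1$, we get $|\alpha_j-\zeta\alpha_j'|_*\ll|4|^{2j}$, with a constant independent of $j$. We apply \eqref{max} to this function with $j=j_0+\ell$, and obtain
$$|A_1-\zeta B_1-(1-\zeta)\Gamma_1|\ll|\Delta|^4.$$
But by \eqref{square}, $A_1-\zeta B_1=\Delta B_0^2(\zeta^2-\zeta+o(1))$ has absolute value $\asymp|\Delta|^3$, while $|\Gamma_1|\ll|\eta|^2\ll|\Delta|^4$. This contradiction finishes the proof.
\end{proof}

\subsection{Counting labels}
Put $N=4^n$. If two of the orbits agree at time $m$, then $D\ll4^m$. So Proposition~\ref{two-adic} shows that $D\asymp N$, and that the points $a^{(i)}_{n-B}(t)$ are pairwise distinct for some fixed $B$. Thus Theorem~\ref{runge} applies. The next lemma shows that there are too few labels for its conclusion to hold.

\begin{lemma}\label{few}
For every $\eps>0$ there is $T$ with the following property. For each fixed $k$, outside a set of places whose contribution to $\hhat(t)$ is at most $\eps+o(1)$, the label takes at most $4^kT$ values.
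\end{lemma}

\begin{proof}
For $j$ large, put $u_i=\Phi(a_j^{(i)})/\Phi(a_j^{(1)})$, $i=2,3$. At a conjugate $t'$ of $t$ where these are defined, they lie in $\U_N$, and the label is a power of $(u_2,u_3)$. Near such a point $u_2$ is nonconstant, as $c_1,c_2$ are unrelated. A fixed equation $u_2^pu_3^q=1$ with $(p,q)\ne(0,0)$ allows at most $(|p|+|q|)4^k$ labels.

Let $P$ be a puncture with uniformizer $s$. At least one $a^{(i)}$ escapes over $K((s))$. If the three escape rates over $K((s))$ are not all equal, then by \eqref{green} no conjugate of $t$ lies near $P$. Here ``near'' means in a fixed neighbourhood at each place, which at almost all places is the whole residue disc. If the rates are equal, we call $P$ \emph{balanced}. In that case $u_2,u_3$ are units of $K[[s]]$, which converge near $P$ and are integral at almost all places. Put $\omega_i=u_i(P)$.

Choose a large finite set $S$ of places of $K$, independent of $\eps$, and containing the Archimedean and $2$-adic places.

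\smallskip
\emph{Places $v\notin S$.} If $G_v(t')>0$, then $t'$ lies in the residue disc of a balanced puncture $P$. There $G_v\ll\log|s|_v^{-1}$ and $|u_i-\omega_i|_v\le|s|_v$, and the $\omega_i$ are units. Suppose $\omega_2^p\omega_3^q=1$ for some $(p,q)\ne(0,0)$. Then $u_2^pu_3^q$ is, at $t'$, an element of $\U_N$ congruent to $1$. So it equals $1$.

Suppose instead that $\omega_2,\omega_3$ are multiplicatively independent. At most one element of $\U_N$ is congruent to $\omega_2$, and $u_2$ takes each value at most $\operatorname{ord}_P(u_2-\omega_2)$ times on the disc. So the disc contains $O(1)$ conjugates. Each of them satisfies $|\omega_i^N-1|_v\le|s(t')|_v$. The total contribution is therefore
$$\ll\frac1D\sum_{v\notin S}\log^+\frac1{\max(|\omega_2^N-1|_v,|\omega_3^N-1|_v)}.$$
For multiplicatively independent numbers this sum is $o(N)$. This is the greatest common divisor theorem of Bugeaud, Corvaja and Zannier \cite{BCZ}, in its number field form \cite{CZ}. So the contribution is $o(1)$.

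\smallskip
\emph{Places $v\in S$.} We discard the conjugates with $G_v<\eps/|S|$, which contribute at most $\eps$. By \eqref{green}, $\log\|f\|_v\le G_v+O(1)$ at every conjugate. So we can fix $j$, depending on $\eps$, such that $u_2,u_3$ are defined at all remaining conjugates, and at their limit points.

Let $v$ be non-Archimedean. The pair $(u_2,u_3)$ lies in the corresponding completion of $K(t)$, and by \eqref{ratio} the order of $u_2$ is at least $4^{n-B-j}$. The local degree is thus $\gg N\gg D$, so only $O(1)$ places of $K(t)$ occur. The labels of the places above any one of them lie in a single cyclic subgroup of $\U_{4^k}^2$, which has at most $4^k$ elements.

Let $v$ be Archimedean. Cover the closure in $\Cbar(\C)$ of the set of remaining conjugates by finitely many small closed discs on which $u_2,u_3$ are holomorphic. On each disc, $\{|u_2|=|u_3|=1\}$ is a finite union of points and compact analytic arcs. The map $(\arg u_2,\arg u_3)/2\pi$ has fibres of bounded size on each arc, and it sends conjugates of $t$ into $N^{-1}\Z^2$. If the image of an arc lies in a line, then either it has at most one rational point, or a fixed equation $u_2^pu_3^q=1$ holds on the arc. Otherwise the image is a finite union of strictly convex arcs, which by Jarn\'ik's theorem \cite{Jarnik} contain $O(N^{2/3})$ points of $N^{-1}\Z^2$.

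Finally, $G_v(t')\ll\log N$ for each of these conjugates. This is clear away from the punctures. Near a balanced puncture we have $0<|u_2(t')-\omega_2|\ll|s(t')|$, and Baker's theorem \cite[Theorem~3.1]{Baker} gives $|\zeta-\omega_2|\ge N^{-O(1)}$ for $\zeta\in\U_N\setminus\{\omega_2\}$. Hence the conjugates which satisfy none of our finitely many equations contribute $O(N^{-1/3}\log N)=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{triple}]
In Theorem~\ref{runge} we have $|E|\ge16^{k-k_0}$, and the places without a label in $E$ contribute $o(\hhat(t))$. So Lemma~\ref{few} gives
$$\hhat(t)\le\eps+o(1)+\bigl(4^{2k_0-k}T+o(1)\bigr)\hhat(t).$$
Choosing first $\eps$ small and then $k$ large, we contradict $\hhat(t)\gg1$.
\end{proof}

\section{Proof of the main theorems}\label{final}

We now deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{all degrees}]
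Clearly (1) implies (3).

Assume (2). By Lemma~\ref{bif}, each critical point is preperiodic at infinitely many algebraic parameters. If $c_j,c_k$ are related on $C$, they are related at all but finitely many parameters, and we choose $t$ with $c_i(t)$ preperiodic. Otherwise $c_j,c_k$ are active, and we may assume that $c_i,c_j$ are related on $C$. We choose $t$ with $c_j(t)$ preperiodic. Then $c_i(t)$ is preperiodic too: either $c_i$ is preperiodic on $C$, or Lemma~\ref{relations} applies to $c_i,c_j$ at a transcendental parameter, and hence on $C$. This proves (1).

Assume now that (3) holds and (2) fails. Along the sequence, $\hhat_{c_j}$ and $\hhat_{c_k}$ are bounded above by \eqref{comparable}, and bounded away from zero by Theorem~\ref{two small}. By Lemma~\ref{relations}, we may assume that $f^m(q(c_j))=f^n(c_k)$ at each $t$, where $q\in\mathcal Q$ is fixed and $m,n$ depend on $t$. Comparing canonical heights shows that $m-n$ is bounded, so we may take it constant. Theorem~\ref{mixed}, applied to $c_i$ and to fixed iterates of $q(c_j)$ and $c_k$, gives a contradiction.
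\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary}]
For $d=3$ use Theorem~\ref{two small}. Let $d\ge4$. If the corollary fails, there is a non-repeating sequence of points of rank at most $d-3$ along which some $\hhat_{c_i}$ tends to $0$. At each of these points, two of the other $d-2$ critical points are related. After passing to a subsequence, this contradicts Theorem~\ref{all degrees}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{quartic}]
We may lift the curve to $\M_4^{cm}$. A quartic has rank at most one exactly when any two of its critical points are related. If, say, $c_2,c_3$ are related on $C$, this holds at all but finitely many of the infinitely many parameters where $c_1$ is preperiodic.

Conversely, suppose that the critical points are pairwise unrelated on $C$, and that $t$ runs through a non-repeating sequence of points of rank at most one. These points are algebraic, because a transcendental point has the generic rank. By Theorem~\ref{all degrees}, we may assume that the three heights $\hhat_{c_i}(t)$ are bounded away from zero. By \eqref{comparable}, their ratios are then bounded.

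We claim that $\mathcal Q=\{z\}$. Otherwise, by the results of \cite{Beardon,SS} recalled in Lemma~\ref{relations}, the generic polynomial $f$ is decomposable or its Julia set has a nontrivial symmetry. Then $f$ is even, or has the form $z^4+\alpha z$. In the first case two critical values coincide. In the second, the critical points are permuted by a rotation commuting with $f$. Both are excluded.

By Lemma~\ref{relations}, the three critical orbits of $f_t$ therefore collide: we have $f_t^{m_1}(c_1)=f_t^{m_2}(c_2)=f_t^{m_3}(c_3)$ for some $m_i\ge1$. Since the ratios of the heights are bounded, so are the differences $m_i-m_{i'}$. Along a subsequence they are constant, and this contradicts Theorem~\ref{triple}.
\end{proof}

\end{document}
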